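\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{qst}[thm]{Question}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthmA}{Theorem A}
\newtheorem*{mainthmB}{Theorem B}
\newtheorem*{maincorC}{Corollary C}
\newtheorem*{maincorD}{Corollary D}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{con}[thm]{Convention}

\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\G}{\Gamma}
\newcommand{\vphi}{\varphi}
\newcommand{\veps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\from}{\colon}
\newcommand{\wt}{\widetilde}
\newcommand{\mD}{\mathcal D}
\newcommand{\mC}{\mathcal C}
\newcommand{\hs}{\mathfrak h}
\newcommand{\out}{\textup{Out}(F_r)}
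\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}

\title{Positivity of $\ell^2$-torsion for exponentially growing outer automorphisms of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the mapping torus of an outer automorphism $\vphi$ of a finite rank free group has nonzero $\ell^2$-torsion exactly when $\vphi$ grows exponentially. When $\vphi$ is atoroidal, we further show that the $\ell^2$-Alexander torsion of the mapping torus determines the stretch factors of both $\vphi$ and $\vphi^{-1}$.
\end{abstract}

\maketitle

\section{Introduction}

A pseudo-Anosov mapping class has two basic numerical invariants, its stretch factor and the hyperbolic volume of its mapping torus. By a theorem of L\"uck and Schick \cite{ls99}, the volume is $-6\pi$ times the $\ell^2$-torsion $\rho^{(2)}$ of the mapping torus. It follows that $\ell^2$-torsion detects whether a mapping class has positive entropy.

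We review what is known for $\out$, where $r\ge2$. Fully irreducible outer automorphisms resemble pseudo-Anosovs in having virtually cyclic centralizers \cite{bfh97}, and finiteness properties of arbitrary centralizers are established in \cite{aghw}. In the ageometric lone axis case, Algom-Kfir and Pfaff \cite{ap} determine the centralizer by means of the translation length along the axis, which is the logarithm of the stretch factor $\lam(\vphi)$. They also draw attention to how little is known about which features of $\vphi$ pass to $\vphi^{-1}$. The stretch factor does not \cite{hm07}. An invariant that does is
\[ \vol(\vphi):=-\rho^{(2)}(G_\vphi),\qquad G_\vphi=F_r\rtimes_\vphi\Z ,\]
which is the natural candidate for the volume of $\vphi$ \cite[\S7.4]{luck}. Clay \cite{clay17} bounded it from above and proved that it vanishes for polynomially growing $\vphi$. The converse was left open. In \cite{clay21} it is derived from a conjectural ``chain flare condition''. We prove it unconditionally.

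\begin{mainthmA}
Let $\vphi\in\out$. Then $\vol(\vphi)>0$ if and only if $\vphi$ is exponentially growing.
\end{mainthmA}

The number $\vol(\vphi)$ is the value at $s=1$ of a function $V_\vphi(s)$, the logarithm of the $\ell^2$-Alexander torsion of $G_\vphi$ \cite{dfl,fk18}. It is defined in Subsection \ref{ss:flow}. This function equals $0$ for small $s$ and $(r-1)\log s$ for large $s$. Dubois, Friedl and L\"uck \cite{dfl} showed that, for a pseudo-Anosov with stretch factor $\lam$, these formulas hold outside $[\lam^{-1},\lam]$. We find the exact thresholds for atoroidal outer automorphisms, a class which contains all ageometric fully irreducibles.

\begin{mainthmB}
Let $\vphi\in\out$ be atoroidal. Then
\begin{enumerate}
\item $V_\vphi(s)=0$ if and only if $s\le\lam(\vphi)^{-1/2}$, and
\item $V_\vphi(s)=(r-1)\log s$ if and only if $s\ge\lam(\vphi^{-1})^{1/2}$.
\end{enumerate}
The two ``if'' statements hold for every $\vphi\in\out$.
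\end{mainthmB}

We record two consequences.

\begin{maincorC}
Let $\vphi\in\out$ be exponentially growing, and put $\alpha=\log\lam(\vphi)$ and $\beta=\log\lam(\vphi^{-1})$. Then
\[ 0<\vol(\vphi)\le\frac{r-1}{2}\cdot\frac{\alpha\beta}{\alpha+\beta}.\]
In particular, the mapping torus of a pseudo-Anosov of a punctured orientable surface $\Sigma$, with stretch factor $\lam$, has hyperbolic volume at most $\frac{3\pi}{2}|\chi(\Sigma)|\log\lam$.
\end{maincorC}

The last bound is half of the bound of Kojima and McShane \cite{km18}.

\begin{maincorD}
Let $G$ be a hyperbolic, virtually compact special group of cohomological dimension $2$, all of whose $\ell^2$-Betti numbers vanish. Then $\rho^{(2)}(G)<0$. This applies to every noncyclic torsion-free group with a two-generator one-relator $C'(1/6)$ presentation.
\end{maincorD}

Our lower bound for $\vol(\vphi)$ depends on the index of a subgroup provided by separability, and we have no estimate for it. Two questions remain.

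\begin{qst}
Is $\vol(\vphi)$ bounded below by a positive multiple, depending only on $r$, of the translation length of $\vphi$ on the free factor complex?
\end{qst}

\begin{qst}
Does all of Theorem B hold when $\vphi$ is not atoroidal?
\end{qst}

The strategy is as follows. The function $V_\vphi$ is computed by a Fuglede--Kadison determinant attached to the transition graph of a train track map, and the cycles of this graph are periodic orbits. If a cohomology class of a finite cover is nonnegative on all periodic orbits, then discarding the orbits on which it is positive cannot increase the determinant (Lemma \ref{jensen}). The main step, Proposition \ref{calibration}, constructs such a class from a hyperplane in a cube complex and identifies the orbits on which it vanishes. These form a horseshoe whose determinant can be computed by free probability (Proposition \ref{lowerbound}). When $G_\vphi$ is not hyperbolic, we construct the class in a Dehn filling.

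Several of these ideas have precedents. Lemma \ref{jensen} is a form of Jensen's inequality. Liu \cite{liu17} used the same convexity to bound leading coefficients of $\ell^2$-Alexander torsions by volume, and Ben Aribi, Friedl and Herrmann \cite{bafh} found leading coefficients larger than $1$. Cones dual to periodic orbits were studied for free-by-cyclic groups in \cite{ahr,dkl}. Hadari \cite{hadari} and Liu \cite{liu20} used the corresponding polytopes in finite covers to find homological eigenvalues off the unit circle, in Liu's case with the help of virtual specialness. Dehn fillings reduce questions about free-by-cyclic groups to the special case in \cite{dhkt}. Lemma \ref{largeQ} is in the spirit of \cite{lw20}.

\section{Preliminary definitions and notation}

We write $F=F_r$ and fix a basis $x_1,\dots,x_r$. For $\Phi\in\vphi$ we write
\[ G=G_\vphi=\gen{F,\tau\mid\tau^{-1}g\tau=\Phi(g)\text{ for }g\in F},\]
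and we let $t\from G\to\Z$ be the homomorphism with kernel $F$ and $t(\tau)=1$.

\subsection{Relative train track maps and Nielsen paths}\label{ss:rtt}

The \emph{stretch factor} of $\vphi$ is
\[ \lam(\vphi)=\lim_{k\to\infty}\Big(\sum_i|\Phi^k(x_i)|\Big)^{1/k}.\]
If $\lam(\vphi)>1$ then $\vphi$ is \emph{exponentially growing}, and otherwise it is polynomially growing. We call $\vphi$ \emph{atoroidal} if it has no nontrivial periodic conjugacy class. Atoroidal outer automorphisms are exponentially growing.

For relative train track maps, legal paths and Nielsen paths, see \cite{bh92,bfh00}. All graph maps send vertices to vertices and are linear on edges. After passing to a power, $\vphi$ has a relative train track representative $f\from\G\to\G$ whose exponentially growing strata have primitive transition matrices. If $\lam(\vphi)>1$, it is the largest of their Perron--Frobenius eigenvalues. Such a stratum $H$ has the following properties.
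\begin{enumerate}
\item[(T1)] If $e$ is an edge of $H$, then no edge of $H$ is cancelled in tightening $f^k(e)$, and the resulting path is $H$-legal. An $H$-legal circuit crossing $H$ grows exponentially \cite[\S5]{bh92}.
\item[(T2)] There are only finitely many indivisible periodic Nielsen paths whose highest stratum is $H$ \cite[Lemma 4.2.5]{bfh00}.
\end{enumerate}

\subsection{Fuglede--Kadison determinants}\label{ss:det}

Let $M$ be a bounded $G$-equivariant operator on a closed invariant subspace of $\ell^2(G)^n$, and let $\tr$ be the von Neumann trace. Put $\|M\|_2^2=\tr M^*M$ and
\[ \log\Delta_G(M)=\lim_{\veps\downarrow0}\tfrac12\tr\log(M^*M+\veps).\]
We use the following standard facts \cite{luck,brown}. The determinant $\Delta_G$ is multiplicative. On a block triangular operator it is the product of the determinants of the diagonal blocks. A matrix over the group ring of a subgroup has the same determinant over that subgroup as over $G$, so we often omit the subscript. Restricting the action to a subgroup of finite index multiplies $\log\Delta$ by the index. If $M(z)$ is a polynomial in $z\in\CC$, then $\log\Delta(M(z))$ is subharmonic. Finally, the \emph{Brown measure} $\mu_M$ satisfies
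\[ \log\Delta(I-zM)=\int\log|1-zw|\,d\mu_M(w).\]

\begin{thm}[{Haagerup--Larsen \cite[Theorem 4.4]{hl00}}]\label{HL}
Let $Q$ be a group, let $P\in\CC Q$, and let $x$ be a nontrivial element of the second factor of $Q*\Z$. The Brown measure of $xP$ is rotation invariant, and the largest modulus of a point of its support is $\|P\|_2$. Consequently, $\Delta(1-zxP)>1$ whenever $|z|\,\|P\|_2>1$.
\end{thm}

Indeed, $x$ is a Haar unitary that is $*$-free from $P$, so $xP$ is $R$-diagonal. The last assertion follows from $\log\Delta(1-zxP)=\int\log^+|zw|\,d\mu_{xP}(w)$.

\subsection{Flow graphs and the function $V_\vphi$}\label{ss:flow}

\begin{df}[Flow graphs]
A \emph{flow graph} for $G$ is a directed graph $\mD$ with a free action of $G$ having finitely many orbits of vertices and arrows, together with:
\begin{itemize}
\item a $G$-invariant sign $\pm1$ on each arrow, and
\item an integer \emph{height} $t$ on the vertices, which increases by $1$ along each arrow and satisfies $t(gu)=t(g)+t(u)$.
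\end{itemize}
We let $A_\mD$ be the signed adjacency operator on the $\ell^2$-space of the vertices, and for $s>0$ we set
\[ V_G(\mD,s)=\log\Delta_G(I-sA_\mD).\]
Paths in $\mD$ are always directed. A flow graph for $G$ is also a flow graph for every finite index subgroup.
\end{df}

Let $f\from\G\to\G$ represent $\vphi$, and let $\wt f$ be its lift with $\wt f(gx)=\Phi(g)\wt f(x)$. Orient each edge $e$ of $\G$ and choose a lift $\wt e$. The flow graph $\mD_1$ has a vertex $(g,e)$ of height $t(g)$ for each $g\in G$ and each edge $e$. Each time that $\wt f(\wt e)$ crosses an edge $g'\wt e'$, there is an arrow
\[ (g,e)\to(g\tau g',e'),\]
whose sign records the direction of the crossing. Paths from $(1,e)$ to $(\tau^kg,e')$ correspond to crossings of $g\wt e'$ by the untightened path $\wt f^k(\wt e)$. A flow graph $\mD_0$ is defined in the same way from the vertices of $\G$.

\begin{df}[$V_\vphi$]
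We set $V_\vphi(s)=V_G(\mD_1,s)-V_G(\mD_0,s)$.
\end{df}

The chain complex of the universal cover of the mapping torus of $f$ is the mapping cone of the chain map given by $I-A_{\mD_1}$ and $I-A_{\mD_0}$. Thus $V_\vphi$ is the logarithm of the $\ell^2$-Alexander torsion associated to $t$, normalized to vanish for small $s$. It does not depend on $f$, and $V_\vphi(1)=\vol(\vphi)$. See \cite{dfl,fk18,clay17}.

Exactly one arrow leaves each vertex of $\mD_0$. Hence $V_G(\mD_0,s)$ is $\log^+s$ times the number of periodic vertices of $f$. In particular,
\begin{equation}\label{eqEdges}
V_\vphi(s)=V_G(\mD_1,s)\qquad\text{for }s\le1 .
\end{equation}

\subsection{Hyperbolic spaces and cube complexes}

We write $(x|y)_w$ for the Gromov product, and use the four point definition of $\delta$-hyperbolicity. The next lemma is the usual local-to-global principle. It places no condition on the lengths of the first and last segments.

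\begin{lem}\label{broken}
Let $y_0,\dots,y_m$ be points of a $\delta$-hyperbolic space. Suppose that $(y_{i-1}|y_{i+1})_{y_i}\le c$ for $0<i<m$, and that $d(y_i,y_{i+1})>2c+3\delta$ for $0<i<m-1$. Then $(y_i|y_k)_{y_j}\le c+2\delta$ whenever $i<j<k$.
\end{lem}

\begin{thm}[\cite{hw15,dkm,agol,hw08}]\label{cubes}
Let $\bar G=\bar F\rtimes\Z$, where $\bar F$ and $\bar G$ are both hyperbolic. Then $\bar G$ acts properly and cocompactly on a CAT(0) cube complex $Y$, and every quasiconvex subgroup of $\bar G$ is separable.
\end{thm}

The cubulation is due to Hagen and Wise when $\bar F$ is free, and to Dahmani, Krishna and Mutanguha in general. Separability is due to Agol and to Haglund and Wise.

We use the combinatorial metric on $Y$, and measure distances to a hyperplane using its carrier. Carriers are convex, and their stabilizers act on them cocompactly. Each $a\in\bar G$ of infinite order \emph{skewers} some hyperplane $W$. This means that $a^k\hs\subsetneq\hs$ for some $k>0$ and some half-space $\hs$ bounded by $W$ \cite{cs11}. No power of $a$ then stabilizes $W$, so the attracting and repelling fixed points $a^+$ and $a^-$ do not lie in $\partial W$. Vertices close to $a^+$ lie in $\hs$, and vertices close to $a^-$ do not.

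\subsection{Relative hyperbolicity and Dehn fillings}

\begin{thm}[{\cite{dl22,ghosh}}]\label{relhyp}
If $\vphi$ is exponentially growing, then $G$ is hyperbolic relative to a finite collection of subgroups $P_i=A_i\rtimes\Z$. Here $A_i=P_i\cap F$ is finitely generated, and the conjugacy class of each element of $A_i$ grows polynomially under $\vphi$.
\end{thm}

If $\vphi$ is atoroidal then $G$ is hyperbolic \cite{brinkmann}, and we take the collection to be empty. Let $X$ be the cusped space \cite{gm08}, a locally finite hyperbolic graph which contains a Cayley graph of $G$. The group $G$ is torsion-free and acts on $X\cup\partial X$ as a convergence group. So each nontrivial element is loxodromic or parabolic. Two nontrivial elements with a common fixed point lie in a common cyclic subgroup or in a common conjugate of some $P_i$.

A finitely generated subgroup $Q\le G$ is \emph{convex cocompact} if its inclusion in $X$ is a quasi-isometric embedding. We write $\Lam Q$ for its limit set. A loxodromic element has a fixed point in $\Lam Q$ if and only if it has a nontrivial power in $Q$.

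\begin{prop}\label{filling}
There is a $\delta$ such that, for each $R$, there is a quotient $\pi\from G\to\bar G$ with kernel $N\le F$ satisfying the following.
\begin{enumerate}
\item The groups $\bar G$ and $\bar F=F/N$ are hyperbolic.
\item The graph $\bar X=N\backslash X$ is $\delta$-hyperbolic.
\item The map $\pi$ is injective on the ball of radius $R$ in $G$, and $X\to\bar X$ is isometric on each ball of radius $R$ centered at an element of $G$.
\end{enumerate}
\end{prop}

\begin{proof}
If there are no $P_i$, take $N=1$. Otherwise, choose characteristic finite index subgroups $N_i\le A_i$ whose nontrivial elements are all very long, and let $N$ be their normal closure in $G$.

The $G$-conjugates of the $A_i$ fall into finitely many $F$-conjugacy classes and form a malnormal family, so $F$ is hyperbolic relative to them. The groups $A_i/N_i$ are finite and the groups $P_i/N_i$ are virtually cyclic. The Dehn filling theorem \cite[Theorem 1.1]{osin}, applied to $F$ and to $G$, therefore gives (1). It also shows that $N\setminus\{1\}$ avoids any prescribed finite set. This gives (3), because $N$ is normal and $X$ is locally finite. Statement (2) is the uniform hyperbolicity of the cusped spaces of long fillings; see \cite[Proposition 2.3]{agm} and \cite{gms}.
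\end{proof}

Since $N\le F$, the homomorphism $t$ descends to $\bar G$.

\section{The inequalities satisfied by $V_\vphi$}

\begin{lem}\label{jensen}
Let $\mD$ be a flow graph for $G$ and let $\xi\from G\to\Z$ be a homomorphism. Let $h$ be an integer function on the vertices that satisfies $h(gu)=\xi(g)+h(u)$ and does not decrease along any arrow. Let $\mD^h$ be obtained from $\mD$ by deleting the arrows along which $h$ increases. Then $V_G(\mD,s)\ge V_G(\mD^h,s)$.
\end{lem}

\begin{proof}
Define $A(z)$ by multiplying the sign of each arrow $u\to u'$ by $z^{h(u')-h(u)}$. This is an equivariant operator and a polynomial in $z$, with $A(1)=A_\mD$ and $A(0)=A_{\mD^h}$. For $|z|=1$ it is conjugate to $A_\mD$ by the unitary operator of multiplication by $z^h$. This conjugation preserves the algebra of equivariant operators and its trace. So the subharmonic function $\log\Delta(I-sA(z))$ is constant on the unit circle, and its value at $0$ is at most that constant.
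\end{proof}

\begin{cor}\label{faces}
Let $\mD$ be a flow graph for $G$.
\begin{enumerate}
\item $V_G(\mD,s)\ge0$.
\item If $\mC$ is the preimage of a strongly connected component of $G\backslash\mD$, then $V_G(\mD,s)\ge V_G(\mC,s)$.
\item Let $v$ be a vertex and let $\xi\from G\to\Z$ be a homomorphism such that $\xi(g)\ge0$ whenever there is a path from $v$ to $gv$. Let $\gamma_1,\dots,\gamma_p$ be distinct paths of the same length $L>0$, where $\gamma_i$ runs from $v$ to $g_iv$ and $\xi(g_i)=0$. Suppose that every path from $v$ to $gv$ with $\xi(g)=0$ is a concatenation of translates of the $\gamma_i$. Then
\[ V_G(\mD,s)\ge\log\Delta\Big(1-s^L\sum_i\pm g_i\Big),\]
where the sign of $g_i$ is the product of the signs along $\gamma_i$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), apply Lemma \ref{jensen} with $h=t$. For (2), order the strongly connected components so that $A_\mD$ is block triangular, and apply (1) to the other diagonal blocks.

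For (3), we may assume by (2) that $G\backslash\mD$ is strongly connected. Let $h(u)$ be the largest value of $\xi(g)$ over those $g$ for which there is a path, possibly trivial, from $gv$ to $u$. This maximum exists: there is a path from $u$ to some $g'v$, and then $\xi(g)\le\xi(g')$. The function $h$ satisfies the hypotheses of Lemma \ref{jensen}. A path from $v$ to $gv$ lies in $\mD^h$ exactly when $\xi(g)=0$.

Let $C$ be the strongly connected component of $G\backslash\mD^h$ containing the image of $v$. The paths of first return to this vertex in $C$ are exactly the images of the $\gamma_i$. There are finitely many of them, so no cycle of $C$ avoids this vertex. The block of $I-sA$ indexed by the other vertices of $C$ is therefore unipotent, and its Schur complement is $1-s^L\sum\pm g_i$. Now apply Lemma \ref{jensen} and (2).
\end{proof}

\begin{prop}\label{basic}
Let $\vphi\in\out$.
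\begin{enumerate}
\item $V_\vphi(s)$ is a nondecreasing convex function of $\log s$.
\item $V_{\vphi^k}(s^k)=kV_\vphi(s)$ for $k\ge1$.
\item $V_\vphi(s)=V_{\vphi^{-1}}(1/s)+(r-1)\log s$.
\item $V_\vphi(s)=0$ for $s\le\lam(\vphi)^{-1/2}$.
\end{enumerate}
\end{prop}

\begin{proof}
Represent $\vphi$ on the rose. Then $A=A_{\mD_1}$ is right multiplication by $\tau J(\Phi)$, where $J(\Phi)$ is the Fox Jacobian, and
\[ V_\vphi(s)=\log\Delta(I-sA)-\log^+s .\]
By the chain rule, $A^k=\tau^kJ(\Phi^k)$ for all $k\in\Z$. As in Lemma \ref{jensen}, $\Delta(I-zA)$ depends only on $|z|$. Factoring $I-s^kA^k$ over the $k$th roots of unity gives
\begin{equation}\label{eqPower}
\log\Delta(I-s^kA^k)=k\log\Delta(I-sA).
\end{equation}
This proves (2).

Let $\partial\from\ell^2(G)^r\to\ell^2(G)$ be right multiplication by the column $(x_i-1)$. It is onto, since $F$ is nonamenable, and it intertwines $A$ with $\tau$. So $\ker\partial$ is invariant under $A$, and $A$ acts on the quotient by an operator similar to $\tau$. As $\log\Delta(1-z\tau)=\log^+|z|$, we obtain
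\[ V_\vphi(|z|)=\log\Delta\big(I-zA|_{\ker\partial}\big).\]
This is a radial subharmonic function on $\CC$, which proves (1).

Writing $\Phi$ as a product of Nielsen automorphisms shows that $\Delta(A)=1$. Hence $\Delta(I-sA)=s^r\Delta(I-s^{-1}A^{-1})$, and (3) follows.

For (4), put $B=s^kA^k$ with $k\ge1$. Since $\tr B=0$ and $\log x\le x-1$, we have
\[ \log\Delta(I-B)\le\tfrac12\tr\big((I-B)^*(I-B)-I\big)=\tfrac12\|B\|_2^2=\tfrac12s^{2k}\sum_i|\Phi^k(x_i)| .\]
If $s<\lam(\vphi)^{-1/2}$, the right side tends to $0$ as $k\to\infty$. By \eqref{eqPower} and Corollary \ref{faces}(1), $V_\vphi(s)=0$. The endpoint follows from (1) by continuity.
\end{proof}

\begin{ex}
An exponential number of orbits is not enough to make a determinant larger than $1$. In $\Z\wr\Z$, with its standard generators $\tau$ and $a$, the elements $x=\tau$ and $y=\tau a$ generate a free semigroup. Nevertheless $\Delta(1-x-y)=1$, since $(x+y)^k$ is $\tau^k$ times a product of $k$ independent copies of $1+a$, and $\log|1+a|$ has mean zero. If instead $x$ and $y$ generate a free group, then $x+y=x(1+x^{-1}y)$, and Theorem \ref{HL} gives $\Delta(1-x-y)>1$. The rest of the paper isolates this second situation inside $\mD_1$.
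\end{ex}

\section{Loops and convex cocompact subgroups}

\begin{con}\label{convention}
In this section and in Subsections \ref{ss:class} and \ref{ss:lower}, $f\from\G\to\G$ is a relative train track map for $\vphi$ whose top stratum $H$ is exponentially growing, with primitive transition matrix and eigenvalue $\lam$. We let $\mD$ be the subgraph of $\mD_1$ spanned by the vertices $(g,e)$ with $e$ in $H$. We fix an edge $e$ of $H$ and put $v=(1,e)$.
\end{con}

By (T1), the path $\wt f^k(\wt e')$ crosses each lift of an edge of $H$ at most once, for every edge $e'$ of $H$. Hence:
\begin{equation}\label{eqUnique}
\text{there is at most one path in $\mD$ from one vertex to another.}
\end{equation}

\begin{df}[Loops]
An element $g\in G$ with $t(g)>0$ is a \emph{loop} if there is a path in $\mD$ from $v$ to $gv$. The first coordinates of the vertices of this path form a sequence $1=g_0,g_1,\dots,g_{t(g)}=g$, which we call the \emph{track} of $g$. For a subgroup $Q\le G$, we let $N_Q(\ell)$ be the number of loops $g\in Q$ with $t(g)=\ell$, and we set
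\[ \operatorname{ent}(Q)=\limsup_{\ell\to\infty}\frac1\ell\log N_Q(\ell).\]
\end{df}

The loops form a semigroup. By \eqref{eqUnique} and primitivity, $\frac1\ell\log N_G(\ell)\to\log\lam$. Along a track, the increments $g_i^{-1}g_{i+1}$ belong to a fixed finite set, and $t(g_i)=i$. So tracks are uniform quasigeodesics for the word metric on $G$, and their images are uniform quasigeodesics in each quotient $\bar G$.

\begin{lem}\label{independent}
There are two loxodromic loops with no common fixed point.
\end{lem}

\begin{proof}
For large $k$, the path $\wt f^k(\wt e)$ crosses two distinct lifts $g\wt e$ and $g'\wt e$ in the same direction. Then $b=\tau^kg$ and $b'=\tau^kg'$ are loops. The element $b^{-1}b'$ is conjugate to $g'g^{-1}$, which is represented by the closed subpath between the two crossings. This is an $H$-legal circuit crossing $H$, so it grows exponentially. Therefore $b$ and $b'$ do not lie in a common conjugate of any $P_i$. Nor do they lie in a common cyclic subgroup, since they are distinct and $t(b)=t(b')\ne0$. So they have no common fixed point.

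For large $n$, the loops $b^nb'^n$ and $b'^nb^n$ are thus loxodromic, with distinct attracting points. Two loxodromic loops with a common fixed point lie in a cyclic group and both have positive $t$, so they have the same attracting point. The lemma follows.
\end{proof}

\begin{lem}\label{pingpong}
Let $Q$ be convex cocompact and let $a$ be a loxodromic element with no nontrivial power in $Q$. For all large $n$, the subgroup $\gen{Q,a^n}$ is convex cocompact and is the free product $Q*\gen{a^n}$.
\end{lem}

\begin{proof}
Since $a^\pm\notin\Lam Q$, the products $(a^i|q)_1$ are bounded for $i\in\Z$ and $q\in Q$. So a geodesic from $1$ to $qa^j$ passes uniformly close to $q$. It follows that $(a^i|qa^j)_1$ is uniformly bounded when $q$ is long. It is also bounded for each of the finitely many remaining $q\ne1$, because $q\{a^\pm\}$ is disjoint from $\{a^\pm\}$.

Given a reduced word in $Q*\gen{a^n}$, apply Lemma \ref{broken} to its two endpoints and the initial points of its $a$-syllables. For large $n$, this bounds its displacement in $X$ below by a linear function of its length.
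\end{proof}

\begin{df}[Rigid loops]
A loop $a$ is \emph{rigid} if $v$ is the only vertex $u$ of height $0$ from which there is a path to $a^ku$ for some $k\ge1$.
\end{df}

Positive powers of rigid loops are rigid.

\begin{lem}\label{rigid}
Let $Q$ be convex cocompact, and suppose that some loxodromic loop has no nontrivial power in $Q$. Then there is a rigid loxodromic loop $a$ such that $\gen{Q,a}=Q*\gen a$ is convex cocompact.
\end{lem}

\begin{proof}
A loop $a=\tau^kg$ determines the lift $f_a=g^{-1}\wt f^k$ of $f^k$. The path of $a$ determines a subinterval of $\wt e$ which $f_a$ expands linearly onto $\wt e$. This subinterval contains a unique fixed point $p_a$.

Suppose that $p_a$ is interior to $\wt e$ and that $a$ is not rigid. Then there is a path from $u$ to $a^ju$, for some $j\ge1$ and some $u=(g',e')\ne v$ with $g'\in F$. In the same way, this path gives a fixed point of $f_a^j$ in the edge $g'\wt e'\ne\wt e$. So $p_a$ is an endpoint of a lift of a periodic Nielsen path, and hence of an indivisible one. That path has highest stratum $H$. By (T2), there is thus a finite set $E\subset\wt e$, containing the endpoints of $\wt e$, such that $a$ is rigid whenever $p_a\notin E$.

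A point of $\wt e$ determines at most two infinite paths from $v$, by following its images under $\wt f$. So the loxodromic loops that are not rigid have only finitely many attracting points in total.

Let $a_0$ be the given loop. By Lemma \ref{independent}, there is a loop $b$ having no fixed point in common with $a_0$. We have $ba_0^+\ne a_0^-$, since otherwise $b$ would conjugate a positive power of $a_0$ to a negative power, contradicting $t(a_0)>0$. So for large $j$ the loops $a_0^jb$ are loxodromic. Their attracting points converge to $a_0^+\notin\Lam Q$ and are different from $a_0^+$. One of these loops is therefore rigid and has no nontrivial power in $Q$. Pass to a power using Lemma \ref{pingpong}.
\end{proof}

The next lemma lets us return from a Dehn filling to $G$. Its proof relies on the fact that $t$ survives in the filling.

\begin{lem}\label{shadow}
Let $K_0\le G$ be convex cocompact, with a fixed finite generating set. There are a quotient $\pi\from G\to\bar G$ as in Proposition \ref{filling} and a constant $C$ such that the following hold.
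\begin{enumerate}
\item The map $\pi$ embeds $K_0$ quasi-isometrically in $\bar G$.
\item If $g$ is a loop with $\pi(g)\in\pi(K_0)$, then $g\in K_0$. Moreover, every vertex of a geodesic of $K_0$ from $1$ to $g$ is within word distance $C$ of the track of $g$.
\end{enumerate}
\end{lem}

\begin{proof}
All constants in this proof are independent of the filling, once the number $R$ in Proposition \ref{filling} is large. Bars denote images in $\bar G\subset\bar X$. Geodesics of $K_0$ are uniform quasigeodesics in $X$. Their images in $\bar X$ are local quasigeodesics, and hence uniform global quasigeodesics. This proves (1).

Let $g_0,\dots,g_m$ be the track of $g$. Let $\sigma_0,\dots,\sigma_n$ be a geodesic of $K_0$ with $\sigma_0=1$ and $\bar\sigma_n=\bar g$. For each $i$, let $\bar\sigma_{j(i)}$ be a point of $\bar\sigma$ closest to $\bar g_i$ in $\bar X$. Thus $j(0)=0$ and $j(m)=n$. Let $\kappa\ge1$ bound $|t|$ on the generators of $K_0$.

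Closest point projection to a quasigeodesic strongly contracts paths that stay far from it. So there are constants $D$ and $C_1$ with the following property. If $i<i'$ are consecutive indices at which the track is within distance $D$ of $\bar\sigma$, then
\[ |j(i')-j(i)|\le\frac{i'-i}{2\kappa}+C_1 .\]
Since $X$ is locally finite, two elements of $\bar G$ at bounded distance in $\bar X$ differ by the image of an element of $G$ of bounded word length. Applying $t$ therefore gives
\[ i'-i\le\kappa|j(i')-j(i)|+C_2 .\]
Together, these two inequalities bound $i'-i$.

Hence $\bar g_i=\bar\sigma_{j(i)}\bar b_i$ for all $i$, where the $b_i\in G$ have bounded word length and $b_0=b_m=1$. The differences $|j(i+1)-j(i)|$ are also bounded. The elements
\[ g_i^{-1}g_{i+1}\qquad\text{and}\qquad b_i^{-1}\sigma_{j(i)}^{-1}\sigma_{j(i+1)}b_{i+1}\]
then have bounded length and the same image in $\bar G$. For large $R$ they are equal. So $g_i=\sigma_{j(i)}b_i$ for all $i$, which gives (2).
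\end{proof}

The following lemma is needed only for Theorem B.

\begin{lem}\label{largeQ}
Suppose that $G$ is hyperbolic and that the collection of the $P_i$ is empty. For each $\veps>0$, there is a quasiconvex subgroup $Q$ with $\operatorname{ent}(Q)>\log\lam-\veps$, such that some loop has no nontrivial power in $Q$.
\end{lem}

\begin{proof}
Let $G$ act on $Y$ as in Theorem \ref{cubes}. Fix a vertex $o$, and let $\delta$ be a hyperbolicity constant. Take high powers $b_1,b_2$ of the two loops of Lemma \ref{independent}, with $t(b_1)=t(b_2)=n$. Since tracks are uniform quasigeodesics, there is a constant $c$ with
\[ (b_1wo\,|\,b_2wo)_o\le c\qquad\text{for every loop }w.\]
Fix $D$ much larger than $c$ and $\delta$. Let $W$ be a hyperplane skewered by $b_1$. After translating $W$ by a power of $b_1$, we have $d(o,W)\ge D$.

Fix a large $\ell$, and then a number $R$ much larger than $\ell$ and $d(o,W)$. The stabilizer of $W$ is separable. So it lies in a finite index subgroup $G_1$ such that distinct $G_1$-translates of $W$ are more than $R$ apart. We call these translates \emph{walls}. Let $U$ be the set of vertices not separated from $o$ by any wall. It is convex, and its stabilizer $Q_1$ in $G_1$ acts on it cocompactly. So $Q_1$ is quasiconvex. Let
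\[ \Omega=\{g\in G\mid go\in U\text{ and $go$ is at distance at least $D$ from every wall}\}.\]
Then $1\in\Omega$, and $Q_1\backslash\Omega$ is finite.

We claim that if $g\in\Omega$ and $w$ is a loop with $t(w)=\ell$, then $gb_1w\in\Omega$ or $gb_2w\in\Omega$. At most one wall is within distance $R/2$ of $go$, and by the choice of $R$ the others play no role. If there is such a wall, write it as $gW'$, and let $y$ be a point of $W'$ closest to $o$. For one of the two points $p=b_iwo$ we have $(p|y)_o\le c+\delta$. By convexity, $(y|y')_o\ge D-O(\delta)$ for all $y'\in W'$. Hence $(p|y')_o\le c+2\delta$ for all $y'\in W'$. It follows that a geodesic from $o$ to $p$ misses $W'$. It also follows that $d(p,W')\ge D$, as $d(o,p)$ is large. This proves the claim.

Form a finite directed graph on $Q_1\backslash\Omega$, with an arrow from $Q_1g$ to $Q_1gb_iw$ for each pair $(i,w)$ as above with $gb_iw\in\Omega$. Every vertex has at least $N_G(\ell)$ outgoing arrows. Choose a terminal strongly connected component that can be reached from $Q_1$. It contains a vertex $Q_1g$ with $g$ a loop, and its spectral radius is at least $N_G(\ell)$. Distinct closed paths at this vertex give distinct loops in $Q=g^{-1}Q_1g$. Thus
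\[ \operatorname{ent}(Q)\ge\frac{\log N_G(\ell)}{\ell+n},\]
which exceeds $\log\lam-\veps$ when $\ell$ is large.

Finally, the positive power $g^k$ lies in $G_1$ for some $k\ge2$. The element $g^kb_1g^{-k}$ skewers the wall $g^kW$, so it has no nontrivial power in $Q_1$. Therefore $g^{k-1}b_1^+\notin\Lam Q$. As in Lemma \ref{rigid}, the attracting points of the loops $g^{k-1}b_1^j$ converge to this point. For large $j$, these loops have no nontrivial power in $Q$.
\end{proof}

\section{Proof of Main Theorems}

\subsection{A virtual cohomology class}\label{ss:class}

\begin{prop}\label{calibration}
Let $\bar G$ be a quotient as in Proposition \ref{filling}. Let $Q*\gen a$ be a quasi-isometrically embedded subgroup of $\bar G$, with $Q$ finitely generated. There is an $n_0$ such that the following holds for all $n\ge n_0$ and $L\ge1$. Put
\[ Z^+=\{z\in a^nQa^n\mid t(z)=L\}.\]
Then there are a finite index subgroup $\bar G'$ containing $Z^+$ and a homomorphism $\xi\from\bar G'\to\Z$ such that, whenever $g\in\bar G'$ is the image of a loop:
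\begin{enumerate}
\item $\xi(g)\ge0$;
\item if $\xi(g)=0$, then $g$ is a product of elements of $Z^+$;
\item if $g\in Z^+$, then $\xi(g)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\bar G$ act on $Y$ as in Theorem \ref{cubes}. Let $W$ be a hyperplane skewered by $a$, and let $\hs$ be its half-space on the side of $a^+$. Let $S$ be the stabilizer of $\hs$, and fix a vertex $o\in\hs$. We regard tracks as sequences in $Y$, by applying them to $o$. Let $C_0$ bound $d(o,W)$ and the distance between consecutive points of any track. The constants $C,C_1,c$ below are independent of $n$, of $L$, and of the number $R$ chosen in Step 1.

\smallskip
\emph{Step 1: the subgroup $K$.} A \emph{letter} is an element
\[ z=a^{\veps n}q\,a^{\veps'n},\qquad\veps,\veps'\in\{\pm1\},\quad q\in Q,\]
such that $q\ne1$ if $\veps\ne\veps'$, and such that
\[ t(z)\equiv\tfrac12(\veps+\veps')L\pmod{3L}.\]
We call $\veps$ and $\veps'$ its initial and terminal signs. The inverse of a letter is a letter. If the terminal sign of a letter $z$ is opposite to the initial sign of a letter $z'$, then $zz'$ is a letter or is trivial. The congruence has the following consequence.
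\begin{equation}\label{eqLetter}
\text{If $z$ is a letter and $t(z)>0$, then $t(z)\ge L$, with equality only if $z\in Z^+$.}
\end{equation}

Since $Q*\gen a$ is quasi-isometrically embedded, a geodesic from $o$ to $zo$ passes within distance $C$ of $a^{\veps n}o$. So as $n\to\infty$, the points $zo$ converge uniformly to $a^+$ or to $a^-$, according to the initial sign of $z$. Recall that $a^\pm\notin\partial W$. There is thus a constant $c$ such that the following hold for all large $n$.
\begin{enumerate}
\item[(a)] We have $zo\in\hs$ if and only if the initial sign of $z$ is positive.
\item[(b)] We have $(zo|p)_o\le c$ for each letter $z$ and each point $p$ within distance $C_0$ of $W$.
\item[(c)] We have $(zo|z'o)_o\le c$ if $z$ and $z'$ have opposite initial signs.
\item[(d)] The minimum of $d(o,zo)$ over all letters is as large as we like, relative to our constants.
\end{enumerate}
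This determines $n_0$. Given $n$ and $L$, fix a much larger number $R$. As $\bar G$ is residually finite, there is a finite index subgroup $S'\le S$ with $d(o,so)\ge R$ for all nontrivial $s\in S'$. Let $K$ be the subgroup generated by $S'$ and the letters.

Write $k\in K\setminus S'$ using as few letters as possible:
\begin{equation}\label{eqNormal}
k=s_0z_1s_1\cdots z_js_j,\qquad s_i\in S',\quad j\ge1.
\end{equation}
If $s_i=1$ for some $0<i<j$, then $z_i^{-1}$ and $z_{i+1}$ have opposite initial signs. Let $p$ and $p'$ be points within distance $C_0$ of $W$ and $kW$ respectively. Consider the sequence
\begin{equation}\label{eqCorners}
p,\quad s_0o,\quad s_0z_1o,\quad s_0z_1s_1o,\quad\dots,\quad s_0z_1\cdots z_jo,\quad p',
\end{equation}
where we omit the repetitions caused by $s_i=1$ for $0<i<j$. We call its interior points \emph{corners}. By (b), (c), (d) and the choice of $S'$, Lemma \ref{broken} applies. So any three of these points, taken in order, have Gromov product at most $c+2\delta$ at the middle one. Distinct corners are also far apart.

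In particular $K$ is quasiconvex. Indeed, take $p=o$ and $p'=ko$. A geodesic from $o$ to $ko$ stays near the broken geodesic through \eqref{eqCorners}. The pieces coming from $S'$ stay near $Ko$, because $S'$ acts cocompactly on $W$. A piece coming from a letter stays near a $K$-translate of $a^{\veps n}Qo$. This too is near $Ko$, because $K$ contains a finite index subgroup of $a^{\veps n}Qa^{-\veps n}$.

\smallskip
\emph{Step 2: the class $\xi$.} The set of $g\in\bar G$ with $d(W,gW)<R$ is a finite union of double cosets of $S'$. Since $K$ is separable, there is a finite index subgroup $\bar G'\ge K$ such that
\begin{equation}\label{eqFar}
d(W,gW)\ge R\qquad\text{for all }g\in\bar G'\setminus K.
\end{equation}
For $g\in\bar G'$, define
\[ \eta(g)=\sum_{hS'\in\bar G'/S'}\big(\mathbf 1_{h\hs}(go)-\mathbf 1_{h\hs}(o)\big),\qquad\xi(g)=t(g)-L\,\eta(g).\]
The sum is finite, because only finitely many hyperplanes separate two vertices and $S'$ has finite index in $S$. Since the family of half-spaces in the sum is $\bar G'$-invariant, $\eta$ is a homomorphism.

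\smallskip
\emph{Step 3: the estimate.} Let $g\in\bar G'$ be the image of a loop, and let $p_0=o,\dots,p_m=go$ be its track in $Y$. Thus $m=t(g)$. We will repeatedly use the following observation. Suppose that $uo$ and $u'o$ are within bounded distance of $p_i$ and $p_{i'}$, where $i\le i'$. Then $t(u)$ and $t(u')$ are within bounded distance of $i$ and $i'$. So
\begin{equation}\label{eqOrder}
t(u')>t(u)\quad\text{if $uo$ and $u'o$ are far apart.}
\end{equation}

List the cosets
\[ h_0S'=S',\quad h_1S',\ \dots,\ h_{k-1}S',\quad h_kS'=gS',\]
where the intermediate ones are all the cosets, other than $S'$ and $gS'$, whose hyperplanes separate $o$ from $go$. Order them so that there are times $0=m_0\le m_1\le\dots\le m_k=m$ with $d(p_{m_i},h_iW)\le C_0$. If $k=1$ and $g\in S'$, then $\eta(g)=0$ and $\xi(g)>0$. We may set this case aside, so consecutive cosets are distinct.

The coset $S'$ contributes at most $0$ to $\eta(g)$, since $o\in\hs$. Every other coset in the list contributes at most $1$. So $\eta(g)\le k$. We will show that
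\begin{equation}\label{eqMain}
m\ge kL,\quad\text{with equality only if $g$ is a product of elements of }Z^+.
\end{equation}
This gives (1) and (2).

Call the step from $i$ to $i+1$ \emph{short} if $h_i^{-1}h_{i+1}\in K$, and \emph{long} otherwise. For a short step, write $h_i^{-1}h_{i+1}$ as in \eqref{eqNormal}, and put
\[ e_i=h_is_0\in h_iS',\qquad f_{i+1}=h_{i+1}s_j^{-1}\in h_{i+1}S'.\]
Apply Step 1 to the points $p_{m_i}$ and $p_{m_{i+1}}$, after translating by $h_i^{-1}$. The part of the track between these two points is a uniform quasigeodesic, so it passes within bounded distance of every corner. Given two corners, it passes near them in their given order. To see this, first find a time at which it is near the later corner, and then use the Gromov product at the earlier corner. In particular,
\[ t(e_i)\ge m_i-C_1\qquad\text{and}\qquad t(f_{i+1})\le m_{i+1}+C_1 .\]
By \eqref{eqOrder} we have $t(z_1)>0$, and if $j>1$ we also have $t(f_{i+1})>t(e_iz_1)$. So \eqref{eqLetter} gives
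\[ t(f_{i+1})-t(e_i)\ge L,\quad\text{with equality only if }e_i^{-1}f_{i+1}\in Z^+ .\]

We now assign an entry time $\alpha_i$ and an exit time $\beta_i$ to each coset in the list.
\begin{itemize}
\item At the two ends, put $f_0=1$, $\alpha_0=0$, $e_k=g$ and $\beta_k=m$.
\item For a short step, put $\beta_i=t(e_i)$ and $\alpha_{i+1}=t(f_{i+1})$.
\item For a long step, put $\beta_i=m_i+C_1+1$ and $\alpha_{i+1}=m_{i+1}-C_1-1$.
\end{itemize}
For a long step, \eqref{eqFar} gives $m_{i+1}-m_i\ge R/C_0-2$. By the choice of $R$, we then have $\alpha_{i+1}-\beta_i>L$. So $\alpha_{i+1}-\beta_i\ge L$ for every step.

We also have $\beta_i\ge\alpha_i$ for every $i$. If one of the steps adjacent to $i$ is long, this inequality holds strictly, by the definitions. Otherwise $f_i$ and $e_i$ are both defined and lie in $h_iS'$. Either they are equal, or $d(f_io,e_io)\ge R$. In the second case, the track passes near $f_io$ no later than time $m_i$, and near $e_io$ no earlier than time $m_i$. So $\beta_i>\alpha_i$ by \eqref{eqOrder}.

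Summing these inequalities gives $m=\beta_k-\alpha_0\ge kL$. If equality holds, then every step is short, $e_i=f_i$ for every $i$, and each $e_i^{-1}f_{i+1}$ lies in $Z^+$. The product of these elements is $f_0^{-1}e_k=g$. This proves \eqref{eqMain}.

Finally, suppose that $g\in Z^+$. By (a), $go\in\hs$ and $g^{-1}o\notin\hs$. So $g\notin S'$, the coset $S'$ contributes $0$ to $\eta(g)$, and the coset $gS'$ contributes $1$. Since $m=L$, \eqref{eqMain} forces $k=1$. Hence $\eta(g)=1$, which proves (3).
\end{proof}

\subsection{The lower bound}\label{ss:lower}

\begin{prop}\label{lowerbound}
Let $Q\le G$ be convex cocompact with $\operatorname{ent}(Q)>0$. Suppose that some loxodromic loop has no nontrivial power in $Q$. Then $V_G(\mD,s)>0$ for every $s>\exp(-\operatorname{ent}(Q)/2)$.
\end{prop}

\begin{proof}
Let $a$ be a rigid loop given by Lemma \ref{rigid}. Put $K_0=Q*\gen a$, generated by $a$ together with a finite generating set of $Q$. Let $\pi\from G\to\bar G$ and $C$ be given by Lemma \ref{shadow}.

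Suppose that $u\in G$ is within word distance $C$ of the track of a loop $g$, and that $0\le t(u)\le t(g)$. Then the vertex of height $t(u)$ on the path of $g$ has the form $ub$, where $b$ belongs to a fixed finite set $B$ of vertices of height $0$. Fix $n\ge|B|$ large enough for Proposition \ref{calibration} to apply to $\pi(Q)*\gen{\pi(a)}$. By the assumption on $s$, we can then choose $\ell$ so that
\begin{equation}\label{eqChoice}
s^{2L}N_Q(\ell)>1,\qquad\text{where }L=\ell+2n\,t(a).
\end{equation}
Apply Proposition \ref{calibration} with these $n$ and $L$. Let $G'=\pi^{-1}(\bar G')$, and pull $\xi$ back to $G'$.

Let $\mathcal Z$ be the finite set of loops $z\in a^nQa^n$ with $t(z)=L$. It contains $a^nqa^n$ for every loop $q\in Q$ with $t(q)=\ell$, so $|\mathcal Z|\ge N_Q(\ell)$. We have $\mathcal Z\subset G'$. The class $\xi$ vanishes on $\mathcal Z$ and is nonnegative on all loops in $G'$.

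We claim that a loop $g\in G'$ with $\xi(g)=0$ is a product of elements of $\mathcal Z$. By Proposition \ref{calibration}(2) and Lemma \ref{shadow},
\[ g=z_1\cdots z_k,\qquad\text{with }z_i\in a^nQa^n\text{ and }t(z_i)=L.\]
It remains to show that each $z_i$ is a loop. For this, it suffices to show that the path of $g$ passes through $uv$ for each $u=z_1\cdots z_i$ with $0<i<k$.

The elements $ua^j$ with $|j|\le n$ lie on a geodesic of $K_0$ from $1$ to $g$, and their heights lie between $0$ and $t(g)$. By Lemma \ref{shadow}(2), the path of $g$ passes through vertices $ua^jb_j$ with $b_j\in B$. As $n\ge|B|$, there are indices $-n\le j_1<j_2\le0$ with $b_{j_1}=b_{j_2}=b$. Then there is a path from $b$ to $a^{j_2-j_1}b$, and rigidity gives $b=v$. So the path of $g$ passes through $ua^jv$ for some $j\le0$. In the same way, it passes through $ua^{j'}v$ for some $j'\ge0$. By \eqref{eqUnique}, it passes through $uv$. This proves the claim.

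By the claim and \eqref{eqUnique}, Corollary \ref{faces}(3) applies to $\mD$, regarded as a flow graph for $G'$. It gives
\[ [G:G']\,V_G(\mD,s)=V_{G'}(\mD,s)\ge\log\Delta\Big(1-s^L\sum_{z\in\mathcal Z}\pm z\Big).\]
The sum equals $a^nPa^n$, where $P\in\Z Q$ and $\|P\|_2^2=|\mathcal Z|$. It is conjugate to $a^{2n}P$ in the group ring of $Q*\gen a$. By \eqref{eqChoice}, $s^L\|P\|_2>1$. So the right side is positive by Theorem \ref{HL}.
\end{proof}

\subsection{Conclusion}

We first reduce to the setting of Convention \ref{convention}. Let $\vphi$ be exponentially growing. By Proposition \ref{basic}(2), we may replace $\vphi$ by a power in both theorems. So we may choose $f\from\G\to\G$ as in Subsection \ref{ss:rtt}, and a stratum $H$ with eigenvalue $\lam(\vphi)$.

The edges of $H$ form a strongly connected component of $G\backslash\mD_1$. Let $\mD$ be its preimage. By \eqref{eqEdges} and Corollary \ref{faces}(2),
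\begin{equation}\label{eqStratum}
V_\vphi(s)\ge V_G(\mD,s)\qquad\text{for }s\le1.
\end{equation}
Consider the union of $H$ and the lower strata, and let $\G'$ be its component containing $H$. The map $f$ restricts to a homotopy equivalence of $\G'$ with top stratum $H$. The outer automorphism it represents is atoroidal if $\vphi$ is. For a suitable choice of lifts, $A_\mD$ is a matrix over the group ring of the mapping torus of $f|_{\G'}$, which is a subgroup of $G$. So in estimating $V_G(\mD,s)$ we may replace $\G$ by $\G'$, and Convention \ref{convention} then holds.

\begin{mainthmA}
Let $\vphi\in\out$. Then $\vol(\vphi)>0$ if and only if $\vphi$ is exponentially growing.
\end{mainthmA}

\begin{proof}
If $\lam(\vphi)=1$, then $\vol(\vphi)=V_\vphi(1)=0$ by Proposition \ref{basic}(4).

Suppose that $\lam(\vphi)>1$. By Lemmas \ref{independent} and \ref{pingpong}, there are loops $b$ and $c$ freely generating a convex cocompact subgroup. Let $Q=\gen{b^2,c^2}$, which is also convex cocompact. Distinct positive words in $b^2$ and $c^2$ are distinct loops, so $\operatorname{ent}(Q)>0$. The loxodromic loop $bc$ has no nontrivial power in $Q$. Proposition \ref{lowerbound} with $s=1$, together with \eqref{eqStratum}, gives $V_\vphi(1)>0$.
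\end{proof}

\begin{mainthmB}
Let $\vphi\in\out$ be atoroidal. Then
\begin{enumerate}
\item $V_\vphi(s)=0$ if and only if $s\le\lam(\vphi)^{-1/2}$, and
\item $V_\vphi(s)=(r-1)\log s$ if and only if $s\ge\lam(\vphi^{-1})^{1/2}$.
\end{enumerate}
The two ``if'' statements hold for every $\vphi\in\out$.
\end{mainthmB}

\begin{proof}
The ``if'' statement in (1) is Proposition \ref{basic}(4). Suppose that $\vphi$ is atoroidal and that $\lam(\vphi)^{-1/2}<s\le1$. Lemma \ref{largeQ} provides a subgroup $Q$ to which Proposition \ref{lowerbound} applies for this $s$. So $V_\vphi(s)>0$ by \eqref{eqStratum}. Since $V_\vphi$ is nondecreasing, it is also positive for $s>1$. This proves (1). Statement (2) follows from (1) for $\vphi^{-1}$ and Proposition \ref{basic}(3).
\end{proof}

\begin{proof}[Proof of Corollary C]
The lower bound is Theorem A. As a function of $\log s$, $V_\vphi$ is convex. It takes the value $0$ at $-\alpha/2$ and the value $(r-1)\beta/2$ at $\beta/2$. The upper bound is the value at $0$ of the chord joining these two points.

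For a pseudo-Anosov we have $\alpha=\beta=\log\lam$ and $r-1=|\chi(\Sigma)|$. The hyperbolic volume of the mapping torus is $6\pi\vol(\vphi)$ by \cite{ls99}.
\end{proof}

\begin{proof}[Proof of Corollary D]
Virtually special groups are virtually residually finite rationally solvable. As the $\ell^2$-Betti numbers of $G$ vanish, the fibering theorem of Kielak and Fisher \cite{kielak,fisher} gives a finite index subgroup $G'$ which maps onto $\Z$ with kernel of type $FP_2(\mathbb Q)$. By Fel'dman's theorem \cite{feldman}, the kernel has rational cohomological dimension at most $1$. It is torsion-free, and hence free. So $G'=G_\vphi$ for some $\vphi$.

Since $G$ is hyperbolic and not cyclic, the kernel has rank at least $2$ and $\vphi$ is atoroidal. Theorem A gives $\rho^{(2)}(G)=\rho^{(2)}(G')/[G:G']<0$.

The one-relator groups in the statement are hyperbolic and have cohomological dimension $2$. They are virtually compact special by \cite{wise04,agol}, and their $\ell^2$-Betti numbers vanish by \cite{dicks}.
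\end{proof}

\end{document}
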